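\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Exact Threshold for Decoding by Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A message $f\in\R^n$ is encoded as $Af\in\R^m$, and an adversary who knows $A$ alters some entries of the codeword. Cand\`es and Tao showed that $\ell_1$-minimization recovers $f$ as long as the altered fraction is at most some $\rho>0$. How large can $\rho$ be?

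We answer this question for Gaussian codes of every rate. If $n/m\to1-\alpha\in(0,1)$, there is a number $\rho_*(\alpha)$, given by a variational formula, below which all errors are corrected and above which some error is not. Both statements hold with overwhelming probability. The same number governs every parity-check matrix with independent, identically distributed subgaussian entries. It is strictly larger than Stojnic's lifted lower bound for every $\alpha$.

Equivalently, we find the exact sparsity up to which basis pursuit recovers all vectors. For Gaussian matrices with $p\ll m$ rows, we also prove that the lower bound $p/(2\ee\log(m/p))$ of Donoho and Tanner is asymptotically exact.
\end{abstract}

\section{Introduction}

\subsection{Correcting adversarial errors}

Let $A$ be an $m$ by $n$ matrix of rank $n<m$. A message $f$ is sent as $Af$ and received as $y=Af+e$, where all we know about $e$ is that it has few nonzero entries. Cand\`es and Tao \cite{CT} proposed to decode with the linear program
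\[
(P_1')\qquad \min_{f'\in\R^n}\|y-Af'\|_{\ell_1}.
\]
Let $F$ be a $p$ by $m$ matrix whose kernel is the range of $A$. Then $f$ is the unique solution of $(P_1')$ exactly when $e$ is the unique solution of
\[
(P_1)\qquad \min\|d\|_{\ell_1}\quad\text{subject to}\quad Fd=Fe.
\]
Write $S_*(F)$ for the largest $S$ such that this happens for every $e$ with at most $S$ nonzero entries. By the null space criterion \cite[Theorem 4.5]{FR}, $S\le S_*(F)$ if and only if
\begin{equation}\label{nsp}
\|x_T\|_{\ell_1}<\|x_{T^c}\|_{\ell_1}\quad\text{for all }x\in\ker F\setminus\{0\}\text{ and all }|T|\le S.
\end{equation}
Our aim is to compute the correctable fraction $S_*(F)/m$.

\subsection{Sufficient conditions for recovery}

The main theorem of \cite{CT} gives $S\le S_*(F)$ when the restricted isometry and orthogonality constants obey $\delta_S+\theta_{S,S}+\theta_{S,2S}<1$. For Gaussian matrices with $p=m/2$, it was used there to correct a fraction $2.3\cdot10^{-4}$ of errors. Cai and Zhang weakened the hypothesis to $\delta_S+\theta_{S,S}<1$ \cite{CZ1}, or alternatively to $\delta_{2S}<1/\sqrt2$ \cite{CZ2}, and showed that these bounds cannot be raised. The criterion has thus reached a sharp form, but it does not determine the correctable fraction of a random code.

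Much better fractions come from studying \eqref{nsp} directly. Donoho \cite{Don} counted the faces of a randomly projected cross-polytope and reached about $0.0447$ at $p=m/2$. Stojnic obtained bounds from Gordon's inequality \cite{Sto1}, and then from a ``lifted'' exponential form of it \cite{Sto2}, improving on Donoho's curve in part of the range. When $p/m\to0$, Donoho and Tanner \cite{DT} proved $S_*\ge(1-o(1))p/(2\ee\log(m/p))$.

These are all lower bounds. The \emph{weak} threshold, at which recovery of one fixed error breaks down, is known exactly and is universal \cite{Don,BLM}. For the \emph{strong} threshold considered here, Dwork, McSherry and Talwar \cite{DMT} found the value $0.239\ldots$ in the limit $n/m\to0$. At a fixed positive rate we know of no earlier determination of it, nor of a proof that $S_*/m$ converges.

\subsection{Innovations}

The vectors violating \eqref{nsp} form a union of exponentially many convex cones, so convex duality cannot show that Gordon's inequality is tight. We regard the search for such a vector as the ground state problem of a spin glass, and prove a Parisi-type formula for it.

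Two features keep the argument short. First, the cost of one additional linear equation is an explicit function of the overlap distribution, and it lies below its tangents. This gives an interpolation bound. Second, the field felt by one additional coordinate can be computed exactly, and it makes that bound tight. The tools come from the theory of the Sherrington--Kirkpatrick model \cite{Pan,Tal}. Section \ref{sec:connections} describes the related work, including recent results on perceptrons.

\subsection{Profiles}

Fix $\alpha\in(0,1)$ and let $g$ be standard normal. For $\gamma\ge0$ and $\Delta>0$, put
\[
\cT_{\gamma,\Delta}\psi(h)=\gamma^{-1}\log\E\exp\big(\gamma\psi(h+\sqrt\Delta\,g)\big),
\]
which for $\gamma=0$ means $\E\psi(h+\sqrt\Delta\,g)$. The value $+\infty$ is allowed.

\begin{definition}
A \emph{profile} is a continuous, concave, nonincreasing, piecewise affine function $\chi:[0,1]\to(0,\infty)$. If $\chi$ has slope $-\gamma_l$ on $[t_{l-1},t_l]$, where $0=t_0<\dots<t_k=1$, we set
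\[
\Delta_l=\alpha\int_{t_{l-1}}^{t_l}\frac{dt}{\chi(t)^2},\qquad
\Lambda_\chi\psi=(\cT_{\gamma_1,\Delta_1}\cdots\cT_{\gamma_k,\Delta_k}\psi)(0).
\]
\end{definition}

Inserting extra breakpoints does not change $\Lambda_\chi$. For $\lambda>0$ and $\nu\ge0$, let
\begin{align}
\phi_{\lambda,\nu}(h)&=\max_{\xi\in\R,\ \sigma=\pm1}\Big\{h\xi-\frac{\lambda\xi^2}2+\nu\sigma|\xi|-1_{\{\sigma=1\}}\Big\}\label{phi}\\
&=\max\Big\{\frac{(|h|-\nu)_+^2}{2\lambda},\ \frac{(|h|+\nu)^2}{2\lambda}-1\Big\}.\notag
\end{align}
We define
\begin{equation}\label{formula}
\cP(\chi,\lambda,\nu)=\frac{\alpha}{2\chi(1)}+\frac\alpha2\int_0^1\frac{dt}{\chi(t)}-\frac\lambda2-\Lambda_\chi\phi_{\lambda,\nu},
\qquad
\rho_*(\alpha)=\sup_{\chi,\lambda,\nu}\cP(\chi,\lambda,\nu).
\end{equation}

\subsection{Main results}

An event has \emph{overwhelming probability} if its probability is at least $1-\ee^{-cm}$ for some $c>0$ and all large $m$.

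\begin{theorem}\label{main}
Let the entries of the $p$ by $m$ matrix $F$ be independent copies of a fixed subgaussian random variable with mean zero and variance one. Suppose that $p/m\to\alpha\in(0,1)$. Then for every $\eps>0$, with overwhelming probability,
\[
|S_*(F)/m-\rho_*(\alpha)|\le\eps.
\]
\end{theorem}

The theorem covers Gaussian and random sign matrices, for example. Since the range of a Gaussian $m$ by $n$ matrix has the same law as the kernel of a Gaussian $m-n$ by $m$ matrix, it settles the decoding problem for Gaussian codes.

\begin{corollary}
Let $A$ be an $m$ by $n$ Gaussian matrix with $n/m\to1-\alpha\in(0,1)$. If $\rho<\rho_*(\alpha)$, then with overwhelming probability $f$ is the unique solution of $(P_1')$ for all $f$ and all $e$ with $\|e\|_{\ell_0}\le\rho m$. If $\rho>\rho_*(\alpha)$, then with overwhelming probability there is such an $e$ for which this fails for every $f$.
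\end{corollary}

Every choice of $(\chi,\lambda,\nu)$ gives a lower bound on the threshold. After a change of variables, constant profiles give the bound of \cite{Sto1} and affine profiles give the lifted bound of \cite{Sto2}. Let $\rho_1(\alpha)$ be the supremum in \eqref{formula} over affine profiles only.

\begin{theorem}\label{strict}
For every $\alpha\in(0,1)$ we have $0<\rho_1(\alpha)<\rho_*(\alpha)$.
\end{theorem}

For codes whose rate tends to one, the threshold has a closed form.

\begin{theorem}\label{highrate}
Let $F$ be Gaussian, with $p/m\to0$ and $\log m=o(p)$. Then, in probability,
\[
S_*(F)=(1+o(1))\,\frac{p}{2\ee\log(m/p)}.
\]
\end{theorem}

The lower bound here is \cite[Theorems 1.4 and 1.5]{DT}, and our contribution is the upper bound. Donoho and Tanner show that the \emph{expected} number of lost faces is large above their curve, which does not by itself make failure likely.

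\subsection{Organization of the paper}

Section \ref{sec:main} derives Theorem \ref{main} from two propositions about a penalized form of \eqref{nsp}. The first concerns Gaussian matrices and is proved in Section \ref{sec:gauss}. The second removes the Gaussian assumption and is proved in Section \ref{sec:univ}. Sections \ref{sec:strict} and \ref{sec:high} prove Theorems \ref{strict} and \ref{highrate}, and Section \ref{sec:disc} is a discussion. Throughout, $\|\cdot\|$ is the Euclidean or operator norm, and $c,C$ are positive constants that may change from line to line.

\section{Proof of the Main Result}\label{sec:main}

\subsection{A penalized null space problem}

For a unit vector $x\in\R^m$ and $\sigma\in\{\pm1\}^m$, let
\[
T_\sigma=\{i:\sigma_i=1\},\qquad a=a(x,\sigma)=m^{-1/2}\sum_i\sigma_i|x_i|\in[-1,1].
\]
The pair $(x,T_\sigma)$ violates \eqref{nsp} when $Fx=0$ and $a\ge0$. We replace these two constraints by penalties. For $\kappa\ge1$ and $a_-=\max(-a,0)$, put
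\[
H(x,\sigma)=|T_\sigma|+\frac\kappa2\|Fx\|^2+\frac{\kappa m}2a_-^2,\qquad
\cE_\kappa(F)=\frac1m\min_{x,\sigma}H(x,\sigma).
\]
When $p<m$, a smallest violation of \eqref{nsp} shows that
\begin{equation}\label{easy}
0\le\cE_\kappa(F)\le(S_*(F)+1)/m\le1.
\end{equation}
Let $G$ denote a standard Gaussian $p$ by $m$ matrix, with $p/m\to\alpha$.

\begin{proposition}\label{ground}
For every $\kappa\ge1$ and every triple $(\chi,\lambda,\nu)$,
\[
\cP(\chi,\lambda,\nu)-\frac1{2\kappa}\Big(\nu^2+\alpha\int_0^1\chi^{-2}\Big)
\le\liminf_m\E\,\cE_\kappa(G)\le\limsup_m\E\,\cE_\kappa(G)\le\rho_*(\alpha).
\]
\end{proposition}

The first inequality and \eqref{easy} imply that $\rho_*(\alpha)\le1$.

\begin{proposition}\label{univ}
Let $F$ be as in Theorem \ref{main}, and fix $\kappa\ge1$ and $\eps>0$. With overwhelming probability, $|\cE_\kappa(F)-\E\,\cE_\kappa(G)|\le\eps$.
\end{proposition}

\subsection{Proof of Theorem \ref{main}}

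We use three known facts. There are $c,C>0$, depending on $\alpha$ and the law of the entries, such that with overwhelming probability
\begin{equation}\label{known}
\|F\|\le C\sqrt m,\qquad \min_{\|y\|=1}\|F^*y\|\ge c\sqrt m,\qquad
\|x\|_{\ell_1}\ge c\sqrt m\,\|x\|\quad(x\in\ker F).
\end{equation}
See \cite{Ver}, \cite{RV} and \cite{MPT}, respectively.

Let $0<\eps<1$. Choose a triple with $\cP>\rho_*-\eps$, and then take $\kappa$ large. By the two propositions, $\cE_\kappa(F)>\rho_*-2\eps$ with overwhelming probability. Then \eqref{easy} gives the lower bound on $S_*(F)$.

For the upper bound, fix a large $\kappa$. With overwhelming probability $\cE_\kappa(F)\le\min(\rho_*+\eps,1)$. A minimizing pair $(x,\sigma)$, with $T=T_\sigma$, then obeys
\[
|T|\le(\rho_*+\eps)m,\qquad\|Fx\|\le\sqrt{2m/\kappa},\qquad a\ge-\sqrt{2/\kappa}.
\]
Let $x'$ be the projection of $x$ onto $\ker F$. By \eqref{known}, $\|x-x'\|\le C/\sqrt\kappa$. Hence $\|x'\|_{\ell_1}\ge c\sqrt m$ and
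\[
\|x'_{T^c}\|_{\ell_1}-\|x'_T\|_{\ell_1}\le C\sqrt{m/\kappa}.
\]
If the left side is at most zero, \eqref{nsp} is violated. Otherwise $\|x'_{T^c}\|_{\ell_1}\ge c\sqrt m/2$. Move the $\lceil\eps m\rceil$ largest entries of $x'_{T^c}$ into $T$, or all of them if there are fewer. This lowers the left side by at least $c\eps\sqrt m$, and makes it negative once $\kappa$ is large enough. In both cases $S_*(F)\le(\rho_*+2\eps)m$. \qed

\section{Gaussian Random Matrices}\label{sec:gauss}

This section proves Proposition \ref{ground}. Fix $\kappa\ge1$ and an inverse temperature $b\ge2$, and put $\beta=b\kappa$. Constants may depend on $b$ and $\kappa$, except that $C_\kappa$ does not depend on $b$.

\subsection{The free energy}

Let $F$ now be a standard Gaussian matrix with $j$ rows and $m$ columns. Let $g_1,g_2,\dots$ be independent centered Gaussian processes on the unit sphere, independent of $F$, with $\E g_k(x)g_k(x')=(x\cdot x')^k$. For $u=(u_0,u_1,\dots)$, set
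\[
Z=\int\exp\Big(-bH(x,\sigma)+m^{2/3}u_0a+m^{1/3}\sum_{k\ge1}2^{-k}u_kg_k(x)\Big)\,d\mu,
\]
where $\mu$ is the uniform probability on pairs $(x,\sigma)$. The terms involving $u$ are a perturbation, and change $\E\log Z$ by $O(m^{2/3})$.

We write $\la\cdot\ra$ for the average over independent samples $(x^l,\sigma^l)$, or \emph{replicas}, from the corresponding Gibbs measure. Their \emph{overlaps} are $R_{ll'}=x^l\cdot x^{l'}$. Put $\varphi_u(m,j)=\E\log Z$. Let $\varphi(m)$ be its average when the $u_k$ are independent and uniform on $[1,2]$ and $j$ is Poisson with mean $\alpha m$.

With $g$ a fresh standard Gaussian vector, Jensen's inequality gives
\begin{equation}\label{rowcost}
\varphi_u(m,j+1)-\varphi_u(m,j)=\E\log\la\ee^{-\beta(g\cdot x)^2/2}\ra\in[-\beta/2,0].
\end{equation}
So making the number of rows Poisson costs only $o(m)$. The function $H/m$ is $\kappa(1+\|F\|^2/m)$-Lipschitz in $x$, and a cap of radius $1/b$ has measure at least $(3b)^{-m}$. Therefore
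\[
\limsup_m\Big|\frac{\varphi(m)}{bm}+\E\,\cE_\kappa(G)\Big|\le\frac{C_\kappa\log b}{b}.
\]
Letting $b\to\infty$, we see that Proposition \ref{ground} follows from the next two lemmas.

\begin{lemma}\label{upper}
If $b$ exceeds all the numbers $\gamma_l$ of the profile $\chi$, then
\[
\limsup_m\frac{\varphi(m)}m\le-b\,\cP(\chi,\lambda,\nu)+\frac b{2\kappa}\Big(\nu^2+\alpha\int_0^1\chi^{-2}\Big).
\]
\end{lemma}

\begin{lemma}\label{lower}
We have $\liminf_m\varphi(m)/m\ge-b\rho_*(\alpha)-\log b-C_\kappa$.
\end{lemma}

\subsection{Cascades}

We recall the facts that we need from \cite[Chapters 2--4]{Pan}; see also \cite[Chapter 14]{Tal}. We identify a probability measure $\zeta$ on $[0,1]$ with its distribution function $\zeta(t)$. Let $\cM$ be the set of finitely supported $\zeta$ with an atom at $1$.

Let $\zeta\in\cM$ have atoms $q_0<\dots<q_r=1$, and put $\zeta_l=\zeta(q_l)$. Its \emph{Ruelle cascade} is a random probability $(w_\omega)$ on the leaves of the infinitely branching tree of depth $r$. Set $Q(\omega,\omega')=q_l$ when the last common ancestor of $\omega$ and $\omega'$ has depth $l$.

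Attach independent marks to the vertices, identically distributed at each depth. The root mark may contain any other randomness. Let $X_r$ be a function of the marks on a path from the root to a leaf, with $X_r$ and $\ee^{X_r}$ integrable given the root mark. Write $X(\omega)$ for its value on the path to $\omega$. Define
\[
X_l=\zeta_l^{-1}\log\E_{l+1}\exp(\zeta_lX_{l+1}),
\]
where $\E_{l+1}$ integrates over the mark at depth $l+1$.

\begin{itemize}
\item[(C1)] Given the root mark, $\log\sum_\omega w_\omega\ee^{X(\omega)}$ has mean $X_0$, and its variance is bounded in terms of $\zeta$ alone.
\item[(C2)] Sample two leaves with weights proportional to $w_\omega\ee^{X(\omega)}$, and average over all the randomness. Then $Q(\omega^1,\omega^2)$ has law $\zeta$. Given that it equals $q_l$, the marks on the two paths are generated with the transition densities $\exp(\zeta_i(X_{i+1}-X_i))$. They are shared down to depth $l$ and conditionally independent afterwards.
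\end{itemize}

For a positive function $\chi$, write $\pi_\chi(t)=\int_0^{t_+}\chi^{-2}$. Suppose $\chi$ is a profile with $-\chi'=\zeta$. Summing Gaussian marks along paths gives a field $z_\omega$ with covariance $\alpha\pi_\chi(Q)$. By (C1), for Lipschitz $\psi$,
\begin{equation}\label{rep}
\E\log\sum_\omega w_\omega\ee^{\psi(z_\omega)}=\Lambda_\chi\psi.
\end{equation}
Directly from the definition, we also have the scaling rule
\begin{equation}\label{scale}
\Lambda_{\chi/b}\,[\,b\psi(\cdot/b)\,]=b\Lambda_\chi\psi.
\end{equation}

If $\zeta_n\in\cM$ converge weakly to $\zeta$, the arrays $(Q(\omega^l,\omega^{l'}))$ sampled from their cascades converge in law to a limit depending only on $\zeta$. Call a sequence of Gibbs measures \emph{regular with law $\zeta$} if its overlap arrays $(R_{ll'})$ converge in law to this limit.

\begin{itemize}
\item[(C3)] Suppose that a Hamiltonian carries the perturbation $m^{1/3}\sum_{k\ge1}2^{-k}u_kg_k(x)$, with $x$ a unit vector, and that $\E|\log Z-\E\log Z|\le C\sqrt m$ uniformly over $0\le u_k\le3$. Then there are sets $U_m$ of parameters in $[1,2]^{\mathbf N}$, with measure tending to one, such that for any choice of parameters in $U_m$ every subsequence of the Gibbs measures has a regular subsequence.
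\end{itemize}

This combines two results. The Ghirlanda--Guerra identities hold on average over $u$ \cite[Theorem 3.2]{Pan}; the proof uses nothing about the configurations except that $R_{11}$ is constant. By Talagrand's positivity principle and Panchenko's ultrametricity theorem \cite{PanU}, an array obeying these identities is a limit of cascade arrays \cite[Chapter 2]{Pan}.

We apply (C3) to $Z$ with any sequence $j\le2m$. We also apply it after enlarging the configuration by a leaf $\omega$ of a fixed cascade, with an added term $\sqrt{(1-\tau)m}\,z_\omega\cdot x$. Here $\tau\in[0,1]$, and $z_\omega\in\R^m$ has independent coordinates as in \eqref{rep}.

The hypothesis of (C3) holds in both cases. By (C1) it is enough to bound the variance of $X_0$, which is $\log Z$ itself if there is no cascade. The gradient of $X_0$ is an average of gradients of the exponent. Its norm is at most $\beta\|F\|$ in the variable $F$, and $O(\sqrt m)$ in the remaining Gaussian variables. The Gaussian Poincar\'e inequality now gives variance $O(m)$.

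After shrinking $U_m$, we may also assume that on $U_m$
\begin{equation}\label{aconc}
\E\big\la|a-\E\la a\ra|\big\ra\to0.
\end{equation}
Indeed, $L=\log Z$ is convex in $u_0$, with $L'=m^{2/3}\la a\ra$ and $L''=m^{4/3}\la(a-\la a\ra)^2\ra$. So $\int_1^2\la(a-\la a\ra)^2\ra\,du_0\le2m^{-2/3}$. With $\bar L=\E L$ and $0<\eta<1$, convexity gives
\[
|L'-\bar L'|(u_0)\le\bar L'(u_0+\eta)-\bar L'(u_0-\eta)+\eta^{-1}\sum_{i=-1}^1|L-\bar L|(u_0+i\eta).
\]
Hence $\int_1^2\E|\la a\ra-\E\la a\ra|\,du_0\le4\eta+Cm^{-1/6}/\eta$. Take $\eta=m^{-1/12}$ and use Markov's inequality.

Finally, we use a standard \emph{transfer principle}. Suppose that, in two sequences of systems, the arrays formed by the overlaps and some other observables of the replicas have the same limit in law. Then Gibbs averages of continuous, uniformly integrable functions of finitely many replicas also have the same joint limit in law. For bounded functions one sees this by writing mixed moments in terms of more replicas, and in general one truncates. The conclusion extends to logarithms and quotients of averages whose logarithms are tight. It extends to their expectations under uniform integrability. Note that the values of a fresh Gaussian field converge in law as soon as their covariance array does.

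\subsection{The effect of one equation}

For a probability measure $\zeta$ on $[0,1]$ and $R$ with law $\zeta$, put
\begin{equation}\label{chizeta}
\chi_\zeta(t)=\frac1\beta+\int_t^1\zeta(s)\,ds=\frac1\beta+1-\E\max(R,t).
\end{equation}

\begin{lemma}\label{row}
Consider Gibbs measures that are regular with law $\zeta$. Let $y_1(x)$ and $y_2(x)$ be the inner products of $x$ with two fresh standard Gaussian vectors.
\begin{itemize}
\item[(i)] $\E\log\la\ee^{-\beta y_1^2/2}\ra\to-\frac12\int_0^1dt/\chi_\zeta(t)$.
\item[(ii)] Let $\la\cdot\ra'$ denote the average after tilting by $\ee^{-\beta(y_1^2+y_2^2)/2}$. Under $\E\la\cdot\ra'$ the law of $R_{12}$ tends to $\zeta$. Moreover, for $l=l'$ as well as $l\ne l'$,
\[
\E\la\Theta_1\Theta_2\ra'\to0,\qquad\text{where }\Theta_i=\beta^2y_i(x^l)y_i(x^{l'})-\pi_{\chi_\zeta}(R_{ll'}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
An increasing and a decreasing function of $|y|$ are negatively correlated. So for any probability measure and any $k>0$,
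\begin{equation}\label{cheb}
\la|y|^k\ee^{-\beta y^2/2}\ra\le\la|y|^k\ra\la\ee^{-\beta y^2/2}\ra.
\end{equation}
Thus $\E\la|y_i|^k\ra'\le\E|g|^k$, where $g$ is standard normal. Together with $-\frac\beta2\la y^2\ra\le\log\la\ee^{-\beta y^2/2}\ra\le0$ and its two-row version, this gives the integrability needed for the transfer principle. Also, $\chi_{\zeta_n}\to\chi_\zeta$ uniformly when $\zeta_n\to\zeta$. It is therefore enough to prove exact identities for a cascade $\zeta\in\cM$, with the $y_i$ replaced by independent fields of covariance $Q$.

Write $\chi=\chi_\zeta$, and let $Y_l$ be the sum of the marks of one field down to depth $l$. Starting from $X_r=-\beta Y_r^2/2$, Gaussian integration gives
\[
X_l=-\frac{Y_l^2}{2\chi(q_l)}-\frac12\int_{q_l}^1\frac{dt}{\chi(t)}.
\]
Since $\E Y_0^2=q_0$ and $\chi$ is constant on $[0,q_0]$, (i) follows from (C1).

Under the transition densities of (C2), $Y_{l+1}$ given $Y_l$ is Gaussian. Its mean is $Y_l\,\chi(q_{l+1})/\chi(q_l)$ and its variance is $(q_{l+1}-q_l)\,\chi(q_{l+1})/\chi(q_l)$. Hence $M_l=Y_l/\chi(q_l)$ is a martingale, with $M_r=\beta Y_r$ and $\E M_l^2=\pi_\chi(q_l)$. It follows that $\Theta_i$ has mean zero given the value of $Q$. For two fields the recursion is additive, so the transition densities factor. Thus $\Theta_1$ and $\Theta_2$ are independent given $Q$. The law of $Q$ is $\zeta$ by (C2), and (ii) follows.
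\end{proof}

\subsection{Proof of Lemma \ref{upper}}

We may assume that $\cP(\chi,\lambda,\nu)>-\infty$. Put $\hat\chi=\chi/b$ and $\pi=\pi_{\hat\chi}$. Let $\zeta\in\cM$ be given by $\zeta=-\hat\chi'$ on $[0,1)$. Let $z_\omega\in\R^m$ have independent coordinates of covariance $\alpha\pi(Q)$.

For $\tau\in[0,1]$, consider configurations $(x,\sigma,\omega)$ with reference measure $\mu\otimes w$. Take a Poisson number of rows with mean $\tau\alpha m$, and add $\sqrt{(1-\tau)m}\,z_\omega\cdot x$ to the exponent. Let $\Phi(\tau)$ be the expected logarithm of the partition function, averaged over $u$. Then $\Phi(1)=\varphi(m)$.

At $\tau=0$ there are no rows. Use $-\kappa a_-^2/2\le\nu a+\nu^2/(2\kappa)$, and put $\xi=\sqrt m\,x$, so that $\|\xi\|^2=m$. By \eqref{phi}, the exponent without the perturbation is at most
\[
\sum_{i=1}^mb\,\phi_{\lambda,\nu}(z_{\omega,i}/b)+bm\Big(\frac\lambda2+\frac{\nu^2}{2\kappa}\Big).
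\]
The recursion in (C1) preserves order and is additive over independent coordinates. So \eqref{scale} gives
\begin{equation}\label{start}
\Phi(0)\le bm\Big(\Lambda_\chi\phi_{\lambda,\nu}+\frac\lambda2+\frac{\nu^2}{2\kappa}\Big)+o(m).
\end{equation}

Now differentiate the Poisson law and use Gaussian integration by parts. We find that $\Phi'(\tau)/(\alpha m)$ is the average, over $u$ and the number $j$ of rows, of the bounded quantity
\[
D=\E\log\la\ee^{-\beta(g\cdot x)^2/2}\ra+\tfrac12\E\la\pi(Q_{12})R_{12}-\pi(1)\ra,\qquad Q_{12}=Q(\omega^1,\omega^2).
\]
Write $\pi(Q)=\int_0^11_{\{Q>t\}}\hat\chi(t)^{-2}dt$, and observe that
\[
R\,1_{\{Q>t\}}\le\max(R,t)-t\,1_{\{Q\le t\}}.
\]
By (C2), $Q_{12}$ has law $\zeta$. So the second term of $D$ is at most
\[
\frac12\int_0^1\frac{\E\la\max(R_{12},t)\ra-1-t\zeta(t)}{\hat\chi(t)^2}\,dt.
\]

Fix $\tau$, any sequence $j\le2m$, and any parameters in $U_m$. Pass to a subsequence that is regular with some law $\zeta'$. By Lemma \ref{row}(i) and \eqref{chizeta},
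\[
\limsup D\le\int_0^1\Big(-\frac1{2\chi_{\zeta'}}-\frac{\chi_{\zeta'}}{2\hat\chi^2}+\frac{1/\beta-t\zeta(t)}{2\hat\chi^2}\Big)\,dt.
\]
By the inequality of arithmetic and geometric means, the first two terms of the integrand add up to at most $-1/\hat\chi$. This eliminates the unknown law $\zeta'$. Since $\zeta/\hat\chi^2=(1/\hat\chi)'$, integration by parts gives
\[
\limsup D\le-\frac1{2\hat\chi(1)}-\frac12\int_0^1\frac{dt}{\hat\chi}+\frac1{2\beta}\int_0^1\frac{dt}{\hat\chi^2}.
\]
The sequences were arbitrary, and the event that $j>2m$ or $u\notin U_m$ has vanishing probability. So the same bound holds for $\limsup\Phi'(\tau)/(\alpha m)$. Integrate over $\tau$, add \eqref{start}, and substitute $\hat\chi=\chi/b$ and $\beta=b\kappa$. This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lower}}

We bound the increments of $\varphi$. Put
\[
D_u(m,j)=\varphi_u(m+1,j)-\varphi_u(m,j)+\alpha\big(\varphi_u(m,j+1)-\varphi_u(m,j)\big).
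\]
Poisson laws with means in $[\alpha m,\alpha(m+1)]$ are within $o(1)$ of one another in total variation. So by \eqref{rowcost}, $\varphi(m+1)-\varphi(m)$ is within $o(1)$ of the average of $D_u(m,j)$, with $j$ Poisson of mean $\alpha(m+1)$.

\medskip\noindent\emph{Step 1: adding a coordinate.}
A uniform point of the unit sphere of $\R^{m+1}$ can be written
\[
\tilde x=\big(\sqrt{1-\xi^2/(m+1)}\;x,\ \xi/\sqrt{m+1}\big),
\]
where $x$ is uniform on the sphere of $\R^m$ and independent of $\xi$. The density of $\xi$ tends locally uniformly to the standard normal density. Let $\sigma'$ be the new sign, $g$ the new column, and $\tilde F$ the enlarged matrix. For a lower bound we may restrict to $|\xi|\le B$, with $B$ fixed.

On this set the overlaps change by $O(1/m)$, and
\[
\tilde a=a+\frac1m\Big(\sigma'|\xi|-\frac{a(1+\xi^2)}2\Big)+O(m^{-2}).
\]
The covariances of the old and new Gaussian perturbations differ by $O(m^{-1/3})$, and so do the terms containing $u_0$. By Gaussian interpolation, replacing the new perturbation with the old one costs $o(1)$. Moreover,
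\begin{align*}
\frac\beta2\big(m\,a_-^2-(m+1)\tilde a_-^2\big)&=\beta a_-\sigma'|\xi|+\frac\beta2a_-^2\xi^2+O(1/m),\\
\frac\beta2\big(\|Fx\|^2-\|\tilde F\tilde x\|^2\big)&=\frac{\beta\xi^2(\|Fx\|^2-\|g\|^2)}{2(m+1)}
-\beta\xi\sqrt{1-\frac{\xi^2}{m+1}}\;\frac{g\cdot Fx}{\sqrt{m+1}}.
\end{align*}
Jensen's inequality with $B=1$ now gives $D_u(m,j)\ge-C(1+j/m)$ for all $u$ and $j$.

Because of this bound, atypical $j$ and $u$ may be discarded. It suffices to prove
\begin{equation}\label{goal}
\liminf D_u(m,j)\ge-b\rho_*-\log b-C_\kappa
\end{equation}
when $j/m\to\alpha$ and $u=u(m)$ lies in the sets $U_m$ for both $j$ and $j-2$ rows. We may also pass to subsequences.

Put $z(x)=-\beta\,g\cdot Fx/\sqrt m$. The expansions above give
\begin{equation}\label{cavity}
\varphi_u(m+1,j)-\varphi_u(m,j)\ge\E\log\Big\la\frac12\sum_{\sigma'=\pm1}\int_{-B}^B\ee^{K}\frac{d\xi}{\sqrt{2\pi}}\Big\ra-o(1),
\end{equation}
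where
\[
K=\xi z(x)+\beta a_-\sigma'|\xi|-b1_{\{\sigma'=1\}}-\frac{\xi^2}2\Big(1+\alpha\beta-\frac{\beta\|Fx\|^2}m-\beta a_-^2\Big).
\]

\noindent\emph{Step 2: the field on the new coordinate.}
Pass to a subsequence along which the systems with $j$ and $j-2$ rows are both regular and $\E\la a\ra\to\bar a$. By Lemma \ref{row}(ii), the two systems have the same law $\zeta$. Write $\chi=\chi_\zeta$ and $\pi=\pi_\chi$.

Define $\Theta_i$ for each row $i$ of $F$ as in Lemma \ref{row}. The rows are exchangeable, and $\E\la\Theta_1^2\ra$ is bounded by \eqref{cheb}. So Lemma \ref{row}(ii) gives $\E\la(m^{-1}\sum_i\Theta_i)^2\ra\to0$. In other words, for all $l$ and $l'$,
\[
\frac{\beta^2}m\,Fx^l\cdot Fx^{l'}-\alpha\pi(R_{ll'})\to0\quad\text{in }L^2.
\]
The first term is the covariance of the field $z$. Taking $l=l'$ also shows that $\beta\|Fx\|^2/m\to\alpha\pi(1)/\beta$. By \eqref{aconc}, $a\to\bar a$.

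Define $\nu$ and $\lambda$ by
\begin{equation}\label{mult}
\nu=\kappa\bar a_-\in[0,\kappa],\qquad b\lambda=1+\alpha\beta-\alpha\pi(1)/\beta-\beta\bar a_-^2\le1+\alpha\beta.
\end{equation}
Put
\[
\psi_B(z)=\log\frac12\sum_{\sigma'=\pm1}\int_{-B}^B
\exp\Big(\xi z+b\nu\sigma'|\xi|-b1_{\{\sigma'=1\}}-\frac{b\lambda\xi^2}2\Big)\frac{d\xi}{\sqrt{2\pi}}.
\]
This function is convex and Lipschitz.

We approximate $\zeta$ from below. For $t<1$ let $\zeta_n(t)=(1-2^{-n})\zeta(2^{-n}\lfloor2^nt\rfloor)$. Then $\zeta_n\in\cM$, the functions $\zeta_n$ increase with $n$, and $\zeta_n\to\zeta$ weakly. The profiles $\chi_n(t)=\chi(0)-\int_0^t\zeta_n$ decrease uniformly to $\chi$.

We have $|K|\le C(1+|z|+\|F\|^2/m)$, and $\E\exp(C\|F\|^2/m)$ stays bounded as $m\to\infty$. So the transfer principle applies. With \eqref{rep}, it shows that the right side of \eqref{cavity} tends to $\lim_n\Lambda_{\chi_n}\psi_B$.

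The operator $\cT_{\gamma,\Delta}$ preserves order and convexity. It is nondecreasing in $\gamma$ and, on convex functions, in $\Delta$. Hence $\Lambda_{\chi_n}\psi_B$ is nondecreasing in $n$. We may therefore fix $n$ and let $B\to\infty$ by monotone convergence. Adding the cost of the new rows from Lemma \ref{row}(i), we obtain, for every $n$,
\begin{equation}\label{almost}
\liminf D_u(m,j)\ge\Lambda_{\chi_n}\psi_\infty-\frac\alpha2\int_0^1\frac{dt}\chi.
\end{equation}

\noindent\emph{Step 3: comparison with $\cP$.}
If $\lambda\le0$, then $\psi_\infty=+\infty$ and \eqref{goal} is trivial. Otherwise $0<\lambda\le1+\kappa$. In the definition of $\psi_\infty(z)$, keep only the sign $\sigma'$ and the interval of radius $1/b$ about the point $\xi$ that maximize \eqref{phi} at $h=z/b$. The linear terms average out, so Jensen's inequality gives
\[
\psi_\infty(z)\ge b\,\phi_{\lambda,\nu}(z/b)-\log b-C_\kappa.
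\]
By \eqref{scale} and the inequality $\cP(b\chi_n,\lambda,\nu)\le\rho_*$,
\[
\Lambda_{\chi_n}\psi_\infty\ge-b\rho_*+\frac\alpha{2\chi_n(1)}+\frac\alpha2\int_0^1\frac{dt}{\chi_n}-\frac{b\lambda}2-\log b-C_\kappa.
\]
Insert this in \eqref{almost} and let $n\to\infty$. The integrals cancel. Also $\alpha/(2\chi(1))=\alpha\beta/2\ge(b\lambda-1)/2$ by \eqref{mult}. This proves \eqref{goal}, and summing the increments of $\varphi$ proves the lemma. \qed

\section{Subgaussian Random Matrices}\label{sec:univ}

We now prove Proposition \ref{univ}. The large coordinates of $x$ are handled by rotation invariance, and the small ones by Lindeberg's replacement method. Below, $\eta>0$ is small. The constants $c,C,\theta_0$ depend on $\kappa$ and the law of the entries, but not on $\eta$.

\subsection{Splitting the sphere}

Write $\cE_\kappa(F)=\min_x\{\Psi(x)+\frac\kappa{2m}\|Fx\|^2\}$, where $\Psi$ is deterministic, $\kappa$-Lipschitz and takes values in $[0,1]$. Put $\ell=\lceil\eta m\rceil$, and take an $\eta$-net of the sphere with at most $(3/\eta)^m$ points.

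For each net point, let $J$ be the positions of its $\ell$ largest coordinates. Round its restriction to $J$ to a point $d$ of a fixed $\eta$-net of the unit ball of $\R^J$. The rounded point $x$ keeps the value of $\Psi$ of the original point. It obeys $\|x\|\le2$, and $|x_i|\le\ell^{-1/2}$ for $i\notin J$.

Group the rounded points into classes $V$ according to $(J,d)$. There are at most $\exp(C\eta\log(1/\eta)m)$ classes. Let $\cE_V(F)$ be the minimum of $\Psi(x)+\frac\kappa{2m}\|Fx\|^2$ over $V$. On the event $\|F\|\le C\sqrt m$,
\begin{equation}\label{split}
|\cE_\kappa(F)-\min_V\cE_V(F)|\le C\eta.
\end{equation}

Fix a class $V$. Let $\tilde F$ be obtained from $F$ by replacing the columns outside $J$ with an independent Gaussian matrix $G'$. By rotation invariance, $\sqrt{\cE_V(\tilde F)}$ has the law of $L(\|F_Jd\|,G')$, where
\[
L(t,G')=\min_{x\in V}\Big(\Psi(x)+\frac\kappa{2m}\|t\,e_1+G'x_{J^c}\|^2\Big)^{1/2}
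\]
and $e_1$ is a fixed unit vector. The function $L$ is $C/\sqrt m$-Lipschitz. The variable $\|F_Jd\|-\sqrt p\,\|d\|$ has subgaussian norm at most $C$ \cite[Theorem 3.1.1]{Ver}.

Put $e_V=(\E L(\sqrt p\,\|d\|,G'))^2\le C$. This number does not depend on the law of $F$. By Gaussian concentration, $X=\sqrt{\cE_V(\tilde F)}-\sqrt{e_V}$ obeys $\E\exp(cmX^2)\le2$. Since $|\cE_V(\tilde F)-e_V|\le C|X|+X^2$, there is $\theta_0>0$ such that
\begin{equation}\label{mgf}
\E\exp\big(\theta m(\cE_V(\tilde F)-e_V)\big)\le2\exp(C\theta^2m),\qquad|\theta|\le\theta_0.
\end{equation}

\subsection{Replacing the entries}

Choose $b$ with $\log(3/\eta)\le\eta b$. Put $\beta=b\kappa$, $s=-\theta/b$, and
\[
Z_V(F)=\sum_{x\in V}\exp\big(-bm\Psi(x)-\beta\|Fx\|^2/2\big).
\]
Then $Z_V(F)^s$ equals $\exp(\theta m\cE_V(F))$ up to a factor between $\ee^{-|\theta|\eta m}$ and $\ee^{|\theta|\eta m}$. We claim that, for $\theta_0$ small enough,
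\begin{equation}\label{lind}
\E Z_V(F)^s\le\ee^{o(m)}\,\E Z_V(\tilde F)^s\quad\text{uniformly in }V.
\end{equation}

We replace one row $r$ at a time. Given the other rows, $Z_V^s$ is a constant multiple of
\[
\psi(r)=\la\ee^{-\beta(r\cdot x)^2/2}\ra^s,
\]
where $\la\cdot\ra$ is a fixed probability on $V$. Since $|s|\beta\le\theta_0\kappa$, Jensen's inequality gives $|\log\psi(r)|\le\theta_0\kappa\la(r\cdot x)^2\ra/2$. In particular $\E\psi\ge c$ for either law of the row. For $i\notin J$, differentiation and \eqref{cheb} give
\[
|\partial_i^3\psi(r)|\le C_\eta\,m^{-3/2}\,\psi(r)\big(1+\la|r\cdot x|^3\ra\big)
\le C_\eta\,m^{-3/2}\big\la\exp(\theta_0\kappa(r\cdot x)^2)\big\ra.
\]
Suppose $r$ has independent entries of either law, and $\theta_0$ is small. Then the last average, multiplied by $|r_i|^3$, has bounded expectation. This remains true when we take the supremum over replacing $r_i$ by $tr_i$, $0\le t\le1$, inside the average.

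The first two moments of the two laws agree. By Taylor's formula, replacing one entry changes $\E\psi$ by $O_\eta(m^{-3/2})$. Replacing the whole row therefore multiplies $\E Z_V^s$ by $1+O_\eta(m^{-1/2})$, and \eqref{lind} follows.

Combining \eqref{mgf} and \eqref{lind}, we get
\[
\E\exp\big(\theta m(\cE_V(F)-e_V)\big)\le\exp\big(C\theta^2m+2|\theta|\eta m+o(m)\big).
\]
For small $\eps$ and $\eta\le\eps/8$, Markov's inequality with $\theta=\pm c\eps$ gives
\[
\P(|\cE_V(F)-e_V|>\eps)\le\exp(-c\eps^2m).
\]
Now take $\eta$ so small that this survives a union bound over the classes, and so that the error in \eqref{split} is at most $\eps$. With overwhelming probability, $\cE_\kappa(F)$ is within $2\eps$ of $\min_Ve_V$. The same is true of $\cE_\kappa(G)$, which takes values in $[0,1]$. This proves Proposition \ref{univ}. \qed

\section{Affine Profiles Are Not Optimal}\label{sec:strict}

We prove Theorem \ref{strict} by showing that a best affine profile exists and can be improved.

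It helps to use accumulated variance as time. Given $0\le\gamma_1\le\dots\le\gamma_k$ and $\Delta_l>0$, put $W=\sum\Delta_l$. Let $\gamma(w)$ take the value $\gamma_l$ on the $l$th of consecutive intervals of lengths $\Delta_l$. Put $y(w)=y_0+\alpha^{-1}\int_0^w\gamma$ and
\begin{equation}\label{Gamma}
\Gamma=\min_{y_0>0}\Big\{\frac\alpha2\,y(W)+\frac12\int_0^W\frac{dw}{y(w)}\Big\}.
\end{equation}
The unique minimizer is characterized by $\int_0^Wy^{-2}=\alpha$. With $t(w)=\alpha^{-1}\int_0^wy^{-2}$, the formula $\chi(t(w))=1/y(w)$ defines the profile with data $(\gamma_l,\Delta_l)$. For this profile,
\[
\cP=\Gamma-\lambda/2-\Lambda_\chi\phi,\qquad\phi=\phi_{\lambda,\nu}.
\]

\subsection{A best affine profile exists}

For an affine profile write $W=s^2$ and $\gamma=r/s$. Then $\Gamma=s\Gamma_\alpha(r)$, where
\[
\Gamma_\alpha(r)=\frac r2+\min_{v>0}\Big\{\frac v2+\frac\alpha{2r}\log\Big(1+\frac rv\Big)\Big\},\qquad\Gamma_\alpha(0)=\sqrt\alpha.
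\]
Take $r=0$, $\lambda=s\sqrt\alpha$ and $\nu=s\nu'$, with $\E(|g|-\nu')_+^2<\alpha$. As $s\to0$, the ratio $\cP/s$ has a positive limit. Hence $\rho_1>0$.

We show that parameters with $\cP\ge\rho_1/2$ stay in a compact set. Choose a bounded random variable $\xi$ with bounded density, and a sign $\sigma=\sigma(\xi)$, such that
\[
\E\xi^2=1,\qquad\E\sigma|\xi|\ge0,\qquad\P(\sigma=1)\le\rho_1/4.
\]
It is enough to put most of the mass very near zero, with $\sigma=-1$ there. The relative entropy of $r\xi$ with respect to $g$ is $r^2/2-\log r+C$. The Gibbs variational inequality and \eqref{phi} then give
\[
\frac\lambda2+\Lambda_\chi\phi\ge\frac{sr}2-\frac{\rho_1}4+\frac sr(\log r-C).
\]
Taking $v=1/r$ in the formula for $\Gamma_\alpha$, we obtain
\[
\cP\le\frac{\rho_1}4+\frac sr\Big(C+\frac\alpha2\log(1+r^2)-\log r\Big).
\]
Since $\alpha<1$, it follows that $r$ is bounded.

Next, $\phi(h)\ge(h^2+\nu^2)/(2\lambda)-1$. So $\cP>-\infty$ forces $\lambda>rs$, and a Gaussian integral gives
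\begin{equation}\label{compact}
\cP\le1-\frac{\nu^2}{2\lambda}-s\big(\Gamma_1(r)-\Gamma_\alpha(r)\big).
\end{equation}
The difference $\Gamma_1-\Gamma_\alpha$ is positive and continuous. Thus $s$ is bounded, and $\nu^2\le2\lambda$. Since $\phi\ge0$, we have $(\lambda+\rho_1)/2\le s\Gamma_\alpha(r)$. This bounds $\lambda$ above and $s$ below. Finally, $\Lambda_\chi\phi\ge s^2/(2\lambda)-1$ bounds $\lambda$ below.

By Fatou's lemma $\cP$ is upper semicontinuous, so the value $\rho_1$ is attained. At a maximizer $\nu>0$. Indeed, for $\nu=0$ we have $\phi=h^2/(2\lambda)$, so \eqref{compact} holds without the term $1$ and gives $\cP<0$.

\subsection{Improving it}

Fix a maximizer. Since $\lambda>\gamma W$, the tilted laws below have Gaussian tails, and we may differentiate under the expectations. Let $X$ be Brownian motion on $[0,W]$, started at zero, with its law tilted by $\exp(\gamma\phi(X_W))$. Put
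\[
M_w=(\cT_{\gamma,W-w}\phi)'(X_w)=\E[\phi'(X_W)\mid X_w].
\]
Then $M$ is a martingale, and $X$ has drift $\gamma M_w$. We have $\partial_\lambda\phi=-(\phi')^2/2$ almost everywhere, so optimality in $\lambda$ gives $\E M_W^2=1$.

Because $\nu>0$, the increasing function $\phi'$ has a jump at some point $h_0$. This is where the two branches in \eqref{phi} cross, or $h_0=0$ if the second branch dominates everywhere. For $w$ near $W$, the event $|X_w-h_0|\le\sqrt{W-w}$ has probability at least $c\sqrt{W-w}$. Given such a value of $X_w$, the point $X_W$ falls on each side of $h_0$ with probability at least $c$. Therefore
\[
1-\E M_w^2=\E\operatorname{Var}(M_W\mid X_w)\ge c\sqrt{W-w}.
\]

Now replace $\gamma$ by $\gamma+\eta$ on $[W-\delta,W]$. For $\gamma>0$, the derivative of $\cT_{\gamma,\delta}\phi$ in $\gamma$ is $\gamma^{-2}$ times the relative entropy of the tilted Gaussian law. For $\gamma=0$ it is half the variance of $\phi$. By Girsanov's theorem in the first case and It\^o's isometry in the second,
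\[
\partial_\eta\Lambda_\chi\phi\big|_{\eta=0}=\frac12\int_{W-\delta}^W\E M_w^2\,dw\le\frac\delta2-c\,\delta^{3/2}.
\]
On the other hand, the envelope theorem in \eqref{Gamma} gives $\partial_\eta\Gamma|_{\eta=0}=\delta/2-O(\delta^2)$. So $\cP$ strictly increases if we take first $\delta$ and then $\eta$ small. This proves Theorem \ref{strict}. \qed

\section{Codes of High Rate}\label{sec:high}

We prove the upper bound in Theorem \ref{highrate}. Put $\ell=\log(m/p)$, fix $\theta>1/\ee$, and let $S=\lceil\theta p/(2\ell)\rceil$. Then $S\to\infty$ and $S=o(p)$. We find $S$ columns whose sum is unusually short, and cancel that sum cheaply with other columns.

\subsection{A short sum of columns}

Set aside $S$ disjoint blocks of $K=\lfloor m/(2S)\rfloor$ columns each. Since $\log K\sim\ell$, we have $K^S\ge\exp(p/(2\ee))$ for large $m$. For a choice $\omega$ of one column from each block, let $Y_\omega$ be $S^{-1/2}$ times the sum of the chosen columns. We claim that, in probability,
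\begin{equation}\label{short}
\min_\omega\|Y_\omega\|^2\le(1/\ee+o(1))\,p.
\end{equation}

Let $L$ be the density of $N(0,\ee^{-1}I_p)$ with respect to $N(0,I_p)$, and put $\bar Z=K^{-S}\sum_\omega L(Y_\omega)$. The probability $d\P^*=\bar Z\,d\P$ is obtained by picking $\omega_0$ uniformly and tilting the law of its columns by $L(Y_{\omega_0})$.

Consider a set $D$ of $qS$ blocks, and let $U_D$ be their contribution to $Y_{\omega_0}$. Under $\P^*$, the vector $U_D$ has law $N(0,qv_qI_p)$, where $v_q=1-q(1-1/\ee)$. Its likelihood ratio $L_D$ with respect to $N(0,qI_p)$ obeys
\[
\log L_D=-\frac p2\log v_q-\frac{1-v_q}2\,V_D,
\]
where $V_D$ is chi-squared with $p$ degrees of freedom. We set $L_\emptyset=1$.

Fix $\eps>0$. There are only $2^S=\ee^{o(p)}$ sets $D$. So with $\P^*$-probability tending to one, $V_D\ge(1-\eps)p$ for all nonempty $D$. The function $I(v)=v-1-\log v$ is convex, with $I(1)=0$ and $I(1/\ee)=1/\ee$. Hence $I(v_q)\le q/\ee$, and on this event
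\[
L_D\le\exp\big(p(I(v_q)+\eps)/2\big)\le K^{|D|}\ee^{\eps p/2}.
\]

If $\omega$ agrees with $\omega_0$ exactly on $D$, the conditional expectation of $L(Y_\omega)$ given the columns of $\omega_0$ is $L_D$. So on the same event, the conditional expectation of $\bar Z$ is at most
\[
\sum_DK^{-|D|}L_D\le2^S\ee^{\eps p/2}.
\]
With $\P^*$-probability tending to one, we thus have both $\bar Z\le\ee^{\eps p}$ and $\|Y_{\omega_0}\|^2\le(1/\ee+\eps)p$. It follows that
\[
\P\big(\min_\omega\|Y_\omega\|^2\le(1/\ee+\eps)p\big)\ge\tfrac12\ee^{-\eps p}.
\]
The function $\min_\omega\|Y_\omega\|$ is $1$-Lipschitz in $F$. By Gaussian concentration, it is at most $\sqrt{(1/\ee+\eps)p}+C\sqrt{\eps p}$ with probability tending to one. Since $\eps$ is arbitrary, \eqref{short} follows.

\subsection{Cancelling it}

At least $m/2$ columns $v_i$ remain. Fix $\eps\in(0,1)$ and put $\tau=(1-\eps)\sqrt{2\ell}$. For a fixed unit vector $w\in\R^p$, the number of remaining columns with $|v_i\cdot w|\ge\tau$ is binomial. Its mean is at least $p\,\ee^{\eps\ell}$ for large $m$. So this number is at least $p\,\ee^{\eps\ell}/2$, except with probability $\exp(-p\,\ee^{\eps\ell}/8)$.

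This survives a union bound over a net of mesh $\sqrt{p/m}$, which has $\exp(O(p\ell))$ points. When $\|F\|\le3\sqrt m$, moving $w$ by $\sqrt{p/m}$ changes at most $9p$ of the inner products by more than $1$. Hence, with probability tending to one, $\max_i|v_i\cdot w|\ge\tau-1$ for every unit vector $w$.

By duality, every $y\in\R^p$ is then a combination $\sum_id_iv_i$ of the remaining columns with $\|d\|_{\ell_1}\le\|y\|/(\tau-1)$. Apply this to $y=\sqrt S\,Y_\omega$, with $\omega$ from \eqref{short}. We get
\[
\|d\|_{\ell_1}\le\frac{1+o(1)}{1-\eps}\sqrt{\frac{Sp}{2\ee\ell}}\le\frac{1+o(1)}{(1-\eps)\sqrt{\ee\theta}}\,S<S,
\]
provided $\eps$ is small. The kernel vector equal to $1$ on the columns of $\omega$ and to $-d$ on the remaining columns violates \eqref{nsp}. Thus $S_*(F)<S$. \qed

\section{Discussion}\label{sec:disc}

\subsection{Connections with other works}\label{sec:connections}

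Lemma \ref{upper} is a bound in the style of Guerra \cite{Gue}. The use of a Ghirlanda--Guerra perturbation to obtain such a bound for a nonconvex interaction goes back to Mourrat \cite{Mou}. Lemma \ref{lower} follows the scheme of Aizenman, Sims and Starr \cite{ASS}, as developed by Panchenko \cite{Pan} and, on the sphere, by Chen \cite{Che}.

The closest results in spin glass theory are the recent variational formulas for Ising and spherical perceptrons \cite{OAI,FS,AL,CM} and for the Hopfield model \cite{Hop}. Our Hamiltonian is a perceptron with a quadratic potential. Those works treat the uniform measure on the cube or the sphere. Here the sphere carries a weight that is not rotation invariant and involves the global quantity $a$, and both the temperature and the constraints must be taken to their limits. We do not use their theorems.

Separating large and small coordinates before a Lindeberg replacement is the method of Oymak and Tropp \cite{OT}. A similar separation appears in \cite{Hop}. In \cite{OT}, the failure half of the universality law is proved for convex sets. Comparing exponential moments lets us treat both halves for the nonconvex set in \eqref{nsp}. The instability caused by a corner of the terminal function, used in Section \ref{sec:strict}, is the mechanism found by Auffinger, Chen and Zeng \cite{ACZ} for the Sherrington--Kirkpatrick model at zero temperature.

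\subsection{Further questions}

Formula \eqref{formula} is not a closed form, and we have not evaluated it numerically. It would be interesting to know how large the gap in Theorem \ref{strict} is, and to describe an optimal profile.

Theorem \ref{main} asks for independent entries in the parity-check matrix $F$. The analogous statement for the coding matrix $A$ is false without further hypotheses. If the entries of $A$ vanish with probability close to one, then each column of $A$ is a sparse codeword, and it violates \eqref{nsp} with a small set $T$.

Finally, our results concern random matrices with independent entries. They do not determine the threshold for partial Fourier matrices, nor the largest value of $S_*(F)$ over all matrices of a given size.

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68 (2003), 214403.

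\bibitem{Hop} A. Ali, J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa and J.-C. Mourrat. Free energy of the Hopfield model. arXiv:2611.03306.

\bibitem{AL} P. M. Aronow and P. Lopatto. The negative spherical perceptron: capacity, isostatic jamming, and full replica symmetry breaking. Preprint, 2026.

\bibitem{ACZ} A. Auffinger, W.-K. Chen and Q. Zeng. The SK model is infinite step replica symmetry breaking at zero temperature. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{BLM} M. Bayati, M. Lelarge and A. Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25 (2015).

\bibitem{CZ1} T. T. Cai and A. Zhang. Compressed sensing and affine rank minimization under restricted isometry. \emph{IEEE Trans. Signal Process.} 61 (2013).

\bibitem{CZ2} T. T. Cai and A. Zhang. Sparse representation of a polytope and recovery of sparse signals and low-rank matrices. \emph{IEEE Trans. Inform. Theory} 60 (2014).

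\bibitem{CT} E. J. Cand\`es and T. Tao. Decoding by linear programming. \emph{IEEE Trans. Inform. Theory} 51 (2005).

\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.

\bibitem{Che} W.-K. Chen. The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18 (2013).

\bibitem{Don} D. L. Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.} 35 (2006).

\bibitem{DT} D. L. Donoho and J. Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. \emph{J. Amer. Math. Soc.} 22 (2009); arXiv:math/0607364.

\bibitem{DMT} C. Dwork, F. McSherry and K. Talwar. The price of privacy and the limits of LP decoding. \emph{Proc. 39th ACM STOC}, 2007.

\bibitem{FR} S. Foucart and H. Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

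\bibitem{FS} Fu and Sohn. Parisi formula for Ising and spherical perceptrons. Preprint, 2026.

\bibitem{Gue} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{MPT} S. Mendelson, A. Pajor and N. Tomczak-Jaegermann. Reconstruction and subgaussian operators in asymptotic geometric analysis. \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{Mou} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{OAI} OpenAI. The free energy of the Ising random perceptron; The free energy of the spherical random perceptron. Preprints, September 2026.

\bibitem{OT} S. Oymak and J. A. Tropp. Universality laws for randomized dimension reduction, with applications. \emph{Inf. Inference} 7 (2018).

\bibitem{PanU} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177 (2013).

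\bibitem{Pan} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{RV} M. Rudelson and R. Vershynin. Smallest singular value of a random rectangular matrix. \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{Sto1} M. Stojnic. Various thresholds for $\ell_1$-optimization in compressed sensing. arXiv:0907.3666.

\bibitem{Sto2} M. Stojnic. Lifting $\ell_1$-optimization strong and sectional thresholds. arXiv:1306.3770.

\bibitem{Tal} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
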